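\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\EE{\mathbb{E}}
\def\KK{\mathbb{K}}
\def\PP{\mathbb{P}}
\def\cP{\mathcal{P}}
\def\cT{\mathcal{T}}
\def\bL{\mathbf{L}}
\def\bT{\mathbf{T}}
\def\sd{\mathsf{d}}
\def\ve{\varepsilon}
\providecommand{\norm}[1]{\lVert#1\rVert}
\providecommand{\sprod}[2]{\langle#1,#2\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Commuting projections and finite elements\\ for general elliptic complexes}
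\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This article determines which elliptic complexes of differential operators with
constant coefficients admit a finite element exterior calculus, that is,
conforming piecewise polynomial subcomplexes with bounded commuting projections.
They are exactly the complexes whose symbol sequence remains exact at all
nonzero complex frequencies.

For such a complex, in any dimension and on any simplicial mesh, we construct
finite elements of every sufficiently large degree with the correct cohomology.
We equip them with commuting projections which are local and bounded in $L^2$,
with the natural scaling when the orders are mixed. The result covers the
Hessian, elasticity and conformal complexes, and every homogeneous operator of
constant complex rank. The projections resemble those of the broken-FEEC
approach of Campos Pinto and G\"u\c{c}l\"u and are built on overlapping patches, where the
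conforming projection can be made to commute with the differential.

For every other elliptic complex, such as the Dolbeault or the self-duality
complex, we show that no such discretization of bounded degree exists on any
sequence of meshes.
\end{abstract}

\tableofcontents

\section{Introduction}

Finite element exterior calculus (FEEC) derives the stability of a mixed method
from two properties: the discrete spaces form a subcomplex, and this subcomplex
admits uniformly bounded commuting projections \cite{AFW}. For the de Rham
complex both are available in every dimension, with projections that are local
\cite{FW} and bounded in $L^2$ \cite{AG}. Elasticity, plate theory and general
relativity involve other complexes, with tensor-valued fields and operators of
higher order. Many of them arise from the Bernstein--Gelfand--Gelfand (BGG)
construction, and their continuous theory is well understood \cite{AH,CapHu}.

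Their discretization has proceeded one family at a time. Conforming simplicial
elements are known for the elasticity, Hessian, divdiv and conformal complexes
in two or three dimensions, see \cite{AW,HuLiang,ChenHuang,CGGH,Huang} and the
references therein. In arbitrary dimension there are tensor-product
constructions on Cartesian grids \cite{BHKS}, and simplicial ones of low
regularity \cite{HuLin}. Local bounded commuting projections on simplicial
meshes have been obtained for Hessian complexes \cite{HLL} and, recently, for
Stokes complexes on three-dimensional Alfeld splits \cite{BLP}. To our knowledge
it has remained open whether every BGG complex has conforming simplicial
elements with bounded commuting projections, and more generally which complexes
do.

A different line of work relaxes conformity. In the broken-FEEC framework of
Campos Pinto and G\"u\c{c}l\"u \cite{CPG}, which extends \cite{CPS}, the discrete
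fields are independent from cell to cell, and a conforming projection $P_h$ maps
them to a given conforming subcomplex. Since the orthogonal projection $Q_h$ on
the broken space is local, so is the dual projection $P_h^*Q_h$. That theory
takes the conforming subcomplex and its bounded commuting projections as a
hypothesis.

In this article we establish this hypothesis, and
we find its exact range of validity. We consider any elliptic complex with
constant coefficients and homogeneous entries. If its symbol sequence is exact
at every nonzero \emph{complex} frequency, we construct conforming finite
elements on all simplicial meshes, with local bounded commuting projections.
Otherwise we prove that piecewise polynomials of bounded degree cannot
approximate the kernels of the complex. The main step is to build
a broken \emph{complex} made of independent fields on overlapping
patches. Both factors of $P_hQ_h$ then have local analogues which commute with
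the differential.

Several tools are borrowed. Our scalar spaces are variants of the smooth
elements of Hu, Lin and Wu \cite{HLW}, see also \cite{ChenHuangLattice}, and
shifting their smoothness along a complex is the principle of \cite{ChenHuang}.
Our hypothesis on degrees of freedom is a form of the finite element systems of
\cite{ChrHu}. Double complexes over patches were used for de Rham projections by
Falk and Winther \cite{FW}, and they go back to the \v{C}ech--de Rham complex
\cite{BT}. Ellipticity over $\CC$ is a classical notion for single operators
\cite{Smith}. Our elements have much higher degrees than the specialized ones
cited above: the aim here is to decide existence and stability, and no numerical
experiments are reported.

Section~\ref{sec:complexes} introduces the complexes and states the main
theorem. The finite elements are built in Section~\ref{sec:fem} and the
projections in Section~\ref{sec:broken}. Section~\ref{sec:analysis} treats Hodge
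Laplace problems and the negative result, and Section~\ref{sec:appl} gives
applications.

\section{Elliptic complexes and their discretization}
\label{sec:complexes}

Let $\Omega\subset\RR^n$, $n\ge2$, be a bounded connected Lipschitz polyhedron.
We consider finitely many Euclidean spaces $\EE^\ell=\RR^{n_\ell}$, $\ell\ge0$,
completed by zero spaces at both ends, and matrices $D^\ell$ of differential
operators with real constant coefficients, which map $\EE^\ell$-valued fields to
$\EE^{\ell+1}$-valued ones and satisfy $D^{\ell+1}D^\ell=0$. The complex is
assumed to be \emph{graded}: each component $i$ of $\EE^\ell$ has an integer
weight $w^\ell_i\ge0$, and the entry $(j,i)$ of $D^\ell$ is homogeneous of order
$w^{\ell+1}_j-w^\ell_i$ (it vanishes if this number is negative). Thus $D$
commutes with translations and with the dilations
\begin{equation}\label{dil}
  u_i(x)\mapsto t^{w^\ell_i}u_i(tx),\qquad t>0 .
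\end{equation}
We call the complex \emph{pure} if all the components of $\EE^\ell$ share one
weight $w^\ell$, strictly increasing with $\ell$. It is \emph{elliptic} if the
sequence of matrices $D^\ell(\xi)$ is exact for all $\xi\in\RR^n\setminus\{0\}$,
and \emph{$\CC$-elliptic} if this holds for all $\xi\in\CC^n\setminus\{0\}$. The
domain complex is
\[
  V^\ell=\{u\in W^\ell: D^\ell u\in W^{\ell+1}\},\qquad W^\ell=L^2(\Omega;\EE^\ell).
\]
We write $\sprod{\cdot}{\cdot}$ for the $L^2$ product, $D^*$ for the formal
adjoint of $D$, and a prime for dual spaces and transposed maps. Level indices
are omitted when no confusion can arise. A map of complexes is a
quasi-isomorphism if it induces isomorphisms in cohomology.

\subsection{Polynomial cohomology}

Let $R=\RR[\partial_1,\dots,\partial_n]$, and let $F_\ell$ be the free $R$-module
of row vectors $\zeta$ of operators acting on $\EE^\ell$-valued fields. It is
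graded by giving degree $w^\ell_i$ to the $i$-th unit vector. With the maps
$\zeta\mapsto\zeta D^{\ell-1}$ these modules form a chain complex $F$.

A polynomial field $u$ has \emph{weight} $q$ if each $u_i$ is homogeneous of
degree $q-w^\ell_i$. Such fields form a complex, whose cohomology is denoted by
$\KK^\ell_q$, and we set $\KK^\ell=\bigoplus_q\KK^\ell_q$. If $\zeta\in F_\ell$
has degree $q$ and $u$ has weight $q$, then $\zeta u$ is a real number. This
pairing is perfect, so that
\begin{equation}\label{Kdual}
  \KK^\ell_q=\big(H_\ell(F)_q\big)' .
\end{equation}

\begin{lemma}\label{lem:alg}
The complex is $\CC$-elliptic if and only if all the $\KK^\ell$ are finite
dimensional. If it is elliptic, there is a homogeneous elliptic operator
$\Theta\in R$ which annihilates all the $H_\ell(F)$.
\end{lemma}

\begin{proof}
A bounded complex of finite free modules over a local ring is exact if and only
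if its reduction modulo the maximal ideal is exact, since both properties amount
to contractibility. Localizing $F\otimes\CC$ at $\xi$, we see that the symbol
sequence fails to be exact precisely on the support of the finitely generated
module $\bigoplus_\ell H_\ell(F)$. This support is the complex zero set of its
annihilator, a homogeneous ideal. The module is finite dimensional if and only
if the support lies in $\{0\}$, which proves the first claim. In the elliptic
case, real homogeneous generators of the annihilator have no common zero in
$\RR^n\setminus\{0\}$. We take for $\Theta$ a sum of even powers of these
generators, all of the same degree (or $\Theta=1$ if the module vanishes).
\end{proof}

For a $\CC$-elliptic complex we fix an integer $m\ge n$ such that
\begin{equation}\label{m}
  w^\ell_i\le m\quad\text{for all }\ell,i,
  \qquad\text{and}\qquad \KK^\ell_q=0\quad\text{for }q>m-n .
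\end{equation}

\subsection{Reduction to the de Rham complex}

By a \emph{scale} we mean a graded $R$-module, that is, a family of vector
spaces $X_w$ with commuting maps $\partial_1,\dots,\partial_n:X_w\to X_{w+1}$. A
scale given only for $0\le w\le m$ is completed by zero. Every scale defines a
complex
\[
  X[\EE]^\ell=\bigoplus_i X_{w^\ell_i}=\Hom_R(F_\ell,X)_0
\]
with differential $D$. We denote by $\Lambda_w$ the de Rham complex in which
$k$-forms have weight $w+k$. Note that it satisfies \eqref{m} when
$0\le w\le m-n$. The following algebraic fact plays the role of the BGG
reduction.

\begin{lemma}\label{lem:red}
For a $\CC$-elliptic complex and any scale $X$,
\[
  \dim H^\ell(X[\EE])\le\sum_j\sum_{w=0}^{m-n}
  \dim\KK^j_w\,\dim H^{\ell-j}(X[\Lambda_w]).
\]
In particular $X[\EE]$ is exact if $X[\Lambda_w]$ is exact for $0\le w\le m-n$.
\end{lemma}

\begin{proof}
Let $I$ be a graded injective resolution of $X$. As $F$ is free, the double
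complex $\Hom_R(F,I)_0$ has the cohomology of $X[\EE]$, and it yields a spectral
sequence with terms $\Ext^i_R(H_j(F),X)_0$ converging to $H^{i+j}(X[\EE])$, see
\cite[Ch.~5]{Weibel}. By \eqref{Kdual}, the module $H_j(F)$ has a composition
series in which the trivial module $\RR$ placed in degree $w$ occurs
$\dim\KK^j_w$ times. This module is resolved by the Koszul complex, which is the
complex $F$ associated with $\Lambda_w$. Its Ext groups in degree $0$ are
therefore the $H^i(X[\Lambda_w])$. The bound follows from the long exact
sequences for Ext.
\end{proof}

\subsection{Main result}

A mesh $\cT$ is a simplicial complex with underlying set $\overline\Omega$. Its
$n$-simplices $K$ are called cells, $h_K=\diam K$, and $\Omega_K$ is the union of
the cells that meet $K$. Its shape constant is the largest ratio between the
diameter and the inradius of a cell. Let $\PP_k$ be the polynomials of degree at
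most $k$, and set
$\norm{u}_{h,U}^2=\sum_i h^{2w^\ell_i}\norm{u_i}^2_{L^2(U)}$.

\begin{theorem}\label{th:main}
Consider a graded elliptic complex.
\begin{enumerate}
\item[(i)] Suppose that it is $\CC$-elliptic, and let $p\ge2^n(m-1)+1$. On every
mesh there are finite element spaces $V^\ell_h\subset V^\ell$, with shape
functions $\prod_i\PP_{p-w^\ell_i}$ and degrees of freedom attached to the
simplices, such that $DV^\ell_h\subset V^{\ell+1}_h$ and
\begin{equation}\label{cohom}
  H^\ell(V_h)\cong\bigoplus_j H^{\ell-j}(\Omega;\RR)\otimes\KK^j .
\end{equation}
There are projections $\pi^\ell_h:W^\ell\to V^\ell_h$ with
\begin{equation}\label{pi}
  D^\ell\pi^\ell_h=\pi^{\ell+1}_hD^\ell\ \text{ on }V^\ell,
  \qquad
  \norm{\pi^\ell_hu}_{h_K,K}\le C\norm{u}_{h_K,\Omega_K}\ \text{ for all }K,
\end{equation}
where $C$ depends only on the complex, $m$, $p$ and the shape constant.
\item[(ii)] Suppose that it is not $\CC$-elliptic, and let $p$ be any degree.
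There are a level $\ell$, a polynomial field $u$ with $D^\ell u=0$, and $c>0$,
such that $\norm{u-v}_{L^2(\Omega)}\ge c$ for every field $v$ which satisfies
$D^\ell v=0$ in $\Omega$ and is piecewise polynomial of degree at most $p$ on
some mesh.
\end{enumerate}
\end{theorem}

\begin{remark}
When the components of $\EE^\ell$ have equal weights, the estimate in \eqref{pi}
is a plain local $L^2$ bound. In case (ii), a commuting map $\pi_h$ into
piecewise polynomials of degree $p$ satisfies $D\pi_hu=0$, so $\pi_hu$ cannot
tend to $u$. The approximation and bounded projection hypotheses of \cite{AFW}
are then incompatible, even for macroelements.
\end{remark}

Part (i) will follow from Lemmas~\ref{lem:cohom} and~\ref{lem:elements} and
Theorem~\ref{th:proj}. Part (ii) is proved in Section~\ref{sec:nogo}.

\section{Conforming finite element complexes}
\label{sec:fem}

In this section and the next one the complex is $\CC$-elliptic. For $p\ge m$ we
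consider the scale $\cP_w=\PP_{p-w}$. The complex $\cP[\EE]$ consists of the
polynomial fields of weights $q\le p$, so its cohomology is $\KK$.

\subsection{Degrees of freedom and cohomology}

Suppose that a space $\Sigma^\ell(e)$ of linear functionals on $\cP[\EE]^\ell$ is
given for every simplex $e\subset\RR^n$. Let $J^\ell(e)$ be the common kernel of
the $\Sigma^\ell(e')$ over all faces $e'\subset e$, including $e$ itself. We
shall only use the following properties.

\begin{assumption}\label{as:fe}
The spaces $\Sigma^\ell(e)$ vary continuously with $e$, and they are transported
by translations and by the dilations \eqref{dil}. Moreover:
\begin{enumerate}
\item[(a)] for every $n$-simplex $K$, the dual of $\cP[\EE]^\ell$ is
$\bigoplus_{e\subset K}\Sigma^\ell(e)$;
\item[(b)] on every mesh, the space $V^\ell_h$ of piecewise $\cP[\EE]^\ell$ fields
with single-valued degrees of freedom is contained in $V^\ell$;
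\item[(c)] for every $e$, the spaces $J^\ell(e)$ form an exact subcomplex of
$\cP[\EE]$.
\end{enumerate}
\end{assumption}

Set $A(e)=\cP[\EE]/J(e)$. By (a) the dual of $A^\ell(e)$ is
$\bigoplus_{e'\subset e}\Sigma^\ell(e')$, and (c) gives
\begin{equation}\label{Dsigma}
  D'\Sigma^{\ell+1}(e)\subset\bigoplus_{e'\subset e}\Sigma^\ell(e').
\end{equation}
Let $X$ be a finite abstract simplicial complex whose vertices are placed in
$\RR^n$ so that no simplex degenerates. We do not require the placement to be an
embedding, as this will be convenient in a compactness argument. Let $V_h(X)$ be
the complex of families $u_e\in A(e)$, $e\in X$, which agree under the maps
$A(e)\to A(e')$ for $e'\subset e$. Its dual is $\bigoplus_{e\in X}\Sigma(e)$, and
$V_h(\cT)=V_h$. For a subcomplex $Y\subset X$, we denote by $V_h(X,Y)$ the
families which vanish on $Y$.

\begin{lemma}\label{lem:cohom}
Under Assumption~\ref{as:fe},
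\[
  H^\ell(V_h(X,Y))\cong\bigoplus_jH^{\ell-j}(X,Y;\RR)\otimes\KK^j .
\]
If $X$ is contractible, the map $\cP[\EE]\to V_h(X)$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
Consider the double complex whose elements of bidegree $(i,\ell)$ assign a value
in $A^\ell(e_0)$ to every flag $e_0\subsetneq\dots\subsetneq e_i$ of $X$, and
vanish on the flags of $Y$. One differential is $D$. The other is the
alternating sum over omitted simplices, with the map $A(e_1)\to A(e_0)$ inserted
in the first term.

Let $C(X,Y)$ be the relative cochain complex of the barycentric subdivision. By
(c), the natural map from $C(X,Y)\otimes\cP[\EE]$ to the double complex is an
isomorphism on $D$-cohomology, hence on total cohomology.

For fixed $\ell$, the degrees of freedom split the other differential. The
summand of a simplex $e$ consists of the $\Sigma^\ell(e)'$-valued relative
cochains on the flags with $e\subset e_0$. These flags form a cone. Those lying
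in $Y$ form a cone if $e\in Y$, and the empty set otherwise. The cohomology in
this direction is therefore $V^\ell_h(X,Y)$, in degree $i=0$, and $V_h(X,Y)$ also
maps quasi-isomorphically to the total complex. The first claim follows from the
K\"unneth formula. For the second one, the constant cochains give a
quasi-isomorphism $\cP[\EE]\to C(X)\otimes\cP[\EE]$ which is compatible with the
two maps above.
\end{proof}

\subsection{Polynomial elements}
\label{sec:elements}

Let
\begin{equation}\label{r}
  r_d=2^{n-1-d}(m-1)+1\quad(0\le d<n),\qquad p\ge2r_0-1=2^n(m-1)+1,
\end{equation}
so that $r_{n-1}=m$ and $r_{d-1}=2r_d-1$. We write $r_e=r_{\dim e}$, and say that
a polynomial vanishes to order $s$ on $e$ if its derivatives of order less than
$s$ vanish there. For $0\le w\le m$ and $\dim e<n$ we set
\[
  J_w(e)=\{u\in\cP_w: u\text{ vanishes to order }r_{e'}-w
  \text{ on every face }e'\subset e\},
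\]
and $J_w(K)=\{0\}$ for an $n$-simplex. For each $e$ these spaces form a scale.

Let $J_w(\partial e)$ be the intersection of the $J_w(e')$ over the proper faces
of $e$. If $e$ is a vertex we define $\Sigma_w(e)$ as the annihilator of
$J_w(e)$, and put $J_w(\partial e)=\cP_w$. Otherwise, let $B_e$ be the ball of
radius $\diam e$ about the barycenter of $e$. Then $\Sigma_w(e)$ consists of the
functionals $u\mapsto\int_{B_e}u\phi$, where $\phi$ ranges over the
$L^2(B_e)$-orthogonal complement of $J_w(e)$ in $J_w(\partial e)$.

\begin{lemma}\label{lem:elements}
The spaces $\Sigma^\ell(e)=\bigoplus_i\Sigma_{w^\ell_i}(e)$ satisfy
Assumption~\ref{as:fe}. The components of weight $w$ of $V^\ell_h$ belong to
$H^{m-w}(\Omega)$.
\end{lemma}

\begin{proof}
By induction on $\dim e$, the common kernel of the $\Sigma_w(e')$, $e'\subset e$,
is $J_w(e)$. Hence $J(e)=J_\bullet(e)[\EE]$.

To verify (a) we use the lattice argument of \cite{HLW,ChenHuangLattice}. Let
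$\lambda^\alpha$, $|\alpha|=p-w$, be the barycentric monomials of a cell $K$, and
let $|\alpha|_{K\setminus e}$ be the sum of the exponents at the vertices outside
$e$. Say that a proper face $e$ \emph{sees} $\alpha$ if
$|\alpha|_{K\setminus e}<r_e-w$, and that $K$ sees every $\alpha$. A polynomial
vanishes to order $r_e-w$ on $e$ exactly when it involves no monomial seen by
$e$. Suppose that $e$ and $e'$ see $\alpha$ and that neither contains the other.
Then
\[
  |\alpha|_{K\setminus(e\cap e')}\le r_e+r_{e'}-2w-2 .
\]
If $e\cap e'$ were empty this would contradict $p\ge2r_0-1$. So it is a face of
smaller dimension than both, $r_{e\cap e'}\ge r_e+r_{e'}-1$, and $e\cap e'$ sees
$\alpha$. Consequently there is a smallest face that sees $\alpha$, which we call
its owner. The space $J_w(e)$ is spanned by the monomials whose owner is not
contained in $e$, and $\dim\Sigma_w(e)$ is the number of monomials owned by $e$.
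These dimensions add up to $\dim\cP_w$ and the common kernel is
$J_w(K)=\{0\}$, which proves (a). The monomial description also shows that the
spaces vary continuously. Their behavior under translations and dilations is
clear from the definition.

Across a facet, the jump of a component of weight $w$ vanishes to order
$r_{n-1}-w=m-w$. This component is thus in $H^{m-w}(\Omega)$. The entries of $D$
acting on it have order at most $m-w$, which gives (b).

For (c) we may assume $\dim e<n$, and by Lemma~\ref{lem:red} it suffices to treat
$\Lambda_w$ with $0\le w\le m-n$. Let $\Phi_0$ be an affine projection onto the
affine hull of $e$, and $\Phi_t(x)=\Phi_0x+t(x-\Phi_0x)$. The Poincar\'e operator
\[
  (\mathcal{I}u)_x(v_1,\dots,v_{k-1})=\int_0^1
  u_{\Phi_t(x)}\big(x-\Phi_0x,\nabla\Phi_t\,v_1,\dots,\nabla\Phi_t\,v_{k-1}\big)\,dt
\]
satisfies $d\mathcal{I}+\mathcal{I}d=I-\Phi_0^*$. As $\Phi_t$ is affine and fixes
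$e$ pointwise, composition with it lowers no vanishing order on a face of $e$ and
does not raise the degree. The factor $x-\Phi_0x$ is affine and vanishes on $e$.
Hence $\mathcal{I}$ maps $k$-forms with coefficients in $J_{w+k}(e)$ to forms
with coefficients in $J_{w+k-1}(e)$. Finally $\Phi_0^*u=0$ for such a $k$-form.
This is clear for $k=n$, and for $k<n$ the coefficients vanish on $e$ because
$w+k<m\le r_e$. Thus $\mathcal{I}$ contracts the complex.
\end{proof}

\section{Broken complexes and commuting projections}
\label{sec:broken}

We now prove the following result. It applies to the elements of
Section~\ref{sec:elements}, and equally to any elements of lower degree that
satisfy the same assumption.

\begin{theorem}\label{th:proj}
Under Assumption~\ref{as:fe} there are projections $\pi^\ell_h:W^\ell\to V^\ell_h$
satisfying \eqref{pi}, with a constant that depends only on the elements and on
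the shape constant of the mesh.
\end{theorem}

\begin{remark}
No assumption is made on the topology of the patches $\Omega_K$, and the mesh
need not be quasi-uniform.
\end{remark}

We shall represent each degree of freedom $\mu$ by a test field $z\mu$, in such a
way that $zD'=D^*z$. The broken-FEEC dual projection provides a first
representation on each patch, which is then corrected.

\subsection{Dual projections on a star}

For $f\in\cT$, the star $\omega_f$ is the subcomplex formed by the cells that
contain $f$ and by their faces. It is a cone, hence contractible. The local
functionals
\[
  L_\ell(f)=V^\ell_h(\omega_f)'=\bigoplus_{e\in\omega_f}\Sigma^\ell(e)
\]
form a chain complex with differential $D'$.

For the test fields we use the scalar elements of Section~\ref{sec:elements},
with the larger degree $\tilde p=p+(n+1)r_0+m$. Let $Y_f$ be the subcomplex of
simplices which either lie in $\partial\Omega$ or do not contain $f$. For
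$0\le w\le m$, let $T_w(f)$ be the space of these elements of weight $m-w$ whose
degrees of freedom vanish on $Y_f$. Its members are supported in $\omega_f$ and
belong to $H^w_0(\Omega)$, and differentiation maps $T_w(f)$ to $T_{w-1}(f)$ for
$w\ge1$. The spaces
\[
  T^\EE_\ell(f)=\bigoplus_iT_{w^\ell_i}(f)
\]
thus form a chain complex with differential $D^*$. The $j$-th row of $D^\ell$ has
order at most $w^{\ell+1}_j$, so by density of the test functions
\begin{equation}\label{ibp}
  \sprod{Du}{y}=\sprod{u}{D^*y},\qquad u\in V^\ell,\quad y\in T^\EE_{\ell+1}(f).
\end{equation}
Every element of $V_h(\omega_f)$ extends to $V_h$. It follows that
\[
  \tau_f:T^\EE(f)\to L(f),\qquad(\tau_fy)(v)=\sprod{v}{y},
\]
is a chain map.

Let $B^\ell(f)$ be the broken space of piecewise $\cP[\EE]^\ell$ fields on
$\omega_f$. Let $P_f:B^\ell(f)\to V^\ell_h(\omega_f)$ be the conforming projection
which averages each degree of freedom over the cells of $\omega_f$ that share it.
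On each cell set $\beta=(\lambda_0\cdots\lambda_n)^{r_0}$. By the choice of
$\tilde p$ we have $\beta B^\ell(f)\subset T^\EE_\ell(f)$. For $\mu\in L_\ell(f)$
we define $b_f\mu\in\beta B^\ell(f)$ by
\begin{equation}\label{bf}
  \sprod{v}{b_f\mu}=\mu(P_fv)\qquad\text{for all }v\in B^\ell(f).
\end{equation}
This only requires the inversion of a weighted mass matrix on each cell. With
$\beta$ replaced by $1$ and $\mu=\sprod{\cdot}{u}$, it is the formula for the dual
projection $P_h^*Q_hu$ of \cite{CPG}.

\begin{lemma}\label{lem:star}
It holds $\tau_fb_f=I$, and the complex $Z(f)=\ker\tau_f$ is exact.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{bf}, since $P_f$ is a projection.

The complement $U$ of $Y_f$ in $\overline\Omega$ is the open star of $f$ with
$\partial\Omega$ removed. The open star is a contractible manifold with boundary
and $U$ is its interior, so $U$ is a contractible open subset of $\RR^n$. By
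Poincar\'e duality, $H^k(\cT,Y_f)=H^k_c(U)$ is $\RR$ for $k=n$ and vanishes
otherwise.

Now consider the pairing with global polynomials, $\tau^0:T_w(f)\to\cP_w'$. It is
onto, as one sees by using $\beta\cP_w$ on one cell. Let $Z^0_w$ be its kernel,
and take first the complex $\Lambda_w$ with $0\le w\le m-n$. Through the Hodge
star, $T^{\Lambda_w}(f)$ is the finite element complex for $\Lambda_{m-n-w}$ on
the pair $(\cT,Y_f)$, with its levels reversed. By Lemmas~\ref{lem:cohom}
and~\ref{lem:elements} its homology is $\RR$, at level $0$. The same holds for
$\cP[\Lambda_w]'$. The map $\tau^0$ is onto at level $0$, so it is a
quasi-isomorphism and its kernel is exact.

The dual spaces $(Z^0_w)'$ form a scale, with the transposes of the maps
$-\partial_i$. We have just shown that its de Rham complexes are exact for
$0\le w\le m-n$. By Lemma~\ref{lem:red}, the kernel of
$\tau^0:T^\EE(f)\to\cP[\EE]'$ is exact, and this map is a quasi-isomorphism. It is
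the composition of $\tau_f$ with $L(f)\to\cP[\EE]'$, which is a quasi-isomorphism
by Lemma~\ref{lem:cohom}. Hence $\tau_f$ is a surjective quasi-isomorphism, and
$Z(f)$ is exact.
\end{proof}

We let $g_f:Z_\ell(f)\to Z_{\ell+1}(f)$ be the Moore--Penrose inverse of $D^*$, for
the norms $\sum_i(\diam\omega_f)^{-2w^\ell_i}\norm{y_i}^2_{L^2}$. By exactness,
\begin{equation}\label{gf}
  D^*g_f+g_fD^*=I\qquad\text{on }Z(f).
\end{equation}

\subsection{A conforming projection that commutes}

If $f'\subset f$ then $L(f)\subset L(f')$ and $T^\EE(f)\subset T^\EE(f')$. After
orienting the simplices we can thus form the chain complexes
\[
  \bL_k=\bigoplus_{f\in\cT}f\otimes L_{k-\dim f}(f),\qquad
  \bT_k=\bigoplus_{f\in\cT}f\otimes T^\EE_{k-\dim f}(f).
\]
The differential of $\bL$ is $\sd=\sd_1+\sd_2$, where
\[
  \sd_1(f\otimes\mu)=\partial f\otimes\mu,\qquad
  \sd_2(f\otimes\mu)=(-1)^{\dim f}f\otimes D'\mu,
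\]
and $\partial f=0$ for a vertex. That of $\bT$ is the same with $D^*$ in place of
$D'$. The dual of $\bL$ is our broken complex: its elements are independent
finite element fields on the stars. The maps $\tau_f$ define a chain map
$\tau:\bT\to\bL$. Another chain map $\ve:\bL\to V_h'$ is given by
$\ve(f\otimes\mu)=\mu$ if $f$ is a vertex, and by $0$ otherwise. The same formula
defines a chain map $\ve$ from $\bT$ to the complex of all test fields.

We need right inverses of $\ve$ and $\tau$ which are chain maps. Both come from
the following elementary form of homological perturbation.

\begin{lemma}\label{lem:lift}
Let $\theta$ be a chain map with a linear right inverse $b$ of degree $0$. Let $g$
be a linear map of degree $1$ on $\ker\theta$ such that $\nu=I-\sd g-g\sd$ is
nilpotent on $\ker\theta$. Then
\begin{equation}\label{lift}
  s=b-g\sum_{i\ge0}\nu^i(\sd b-b\sd)
\end{equation}
is a chain map and $\theta s=I$.
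\end{lemma}

\begin{proof}
Since $\nu$ commutes with $\sd$, the map $G=g(I-\nu)^{-1}$ satisfies
$\sd G+G\sd=I$ on $\ker\theta$. The defect $\eta=\sd b-b\sd$ takes values in
$\ker\theta$, and $\sd\eta=-\eta\sd$. Thus $s=b-G\eta$ is a right inverse of
$\theta$, and $\sd s-s\sd=\eta-(\sd G+G\sd)\eta=0$.
\end{proof}

\begin{lemma}\label{lem:inverses}
There are chain maps $\kappa:V_h'\to\bL$ and $\sigma:\bL\to\bT$ with $\ve\kappa=I$
and $\tau\sigma=I$. The first one maps $\Sigma(e)$ into the summands indexed by
faces of $e$. The second one maps the summand of $f$ into the summands indexed
by faces of $f$.
\end{lemma}

\begin{proof}
Number the vertices, and let $a_e$ be the first vertex of $e$. The conditions
$e\in\omega_f$ and $f\in\omega_e$ are equivalent. Hence $\bL$ is the direct sum
over $e$ of the simplicial chains of $\omega_e$ with coefficients in $\Sigma(e)$.
For $\mu\in\Sigma(e)$ we set
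\[
  b\mu=a_e\otimes\mu,\qquad g(f\otimes\mu)=[a_e,f]\otimes\mu,
\]
where $[a_e,f]$ is the oriented cone over $f$, equal to zero if $a_e\in f$. Then
$\ve b=I$, $\ve g=0$ and $\sd_1g+g\sd_1=I-b\ve$. On $\ker\ve$ this gives
$\nu=-(\sd_2g+g\sd_2)$, which lowers the level of $\mu$ and is nilpotent.
Lemma~\ref{lem:lift} provides $\kappa$. By \eqref{Dsigma}, the span of the spaces
$f\otimes\Sigma(e')$ with $f,e'\subset e$ is invariant under $\sd$ and $g$. It
contains $b\mu$ and $bD'\mu$ for $\mu\in\Sigma(e)$, hence also $\kappa\mu$.

For $\tau$, whose kernel is $\bigoplus_ff\otimes Z(f)$, we take
\[
  b(f\otimes\mu)=f\otimes b_f\mu,\qquad g(f\otimes y)=(-1)^{\dim f}f\otimes g_fy .
\]
By \eqref{gf} we now have $\nu=-(\sd_1g+g\sd_1)$, which lowers $\dim f$ and is
nilpotent. Lemma~\ref{lem:lift} provides $\sigma$. Every factor in \eqref{lift}
maps the summand of $f$ into summands of faces of $f$, so the same holds for
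$\sigma$.
\end{proof}

\begin{remark}
The transpose of $\kappa$ maps the broken complex to $V_h$, and it recovers a
conforming field from its restrictions to the vertex stars. It is a conforming
projection in the sense of \cite{CPG}, with the additional property that it
commutes with the differentials. The transpose of $\ve\sigma$ plays the role of
$Q_h$, and $\pi_h$ will be the product of the two.
\end{remark}

\subsection{Construction and stability of the projections}

\begin{proof}[Proof of Theorem~\ref{th:proj}]
Let $z=\ve\sigma\kappa$. For $u\in W^\ell$ we define $\pi^\ell_hu\in V^\ell_h$ by
\begin{equation}\label{defpi}
  \mu(\pi^\ell_hu)=\sprod{u}{z\mu}\qquad\text{for all }\mu\in(V^\ell_h)'.
\end{equation}
If $v\in V^\ell_h$, then $\sprod{v}{z\mu}=(\ve\tau\sigma\kappa\mu)(v)=\mu(v)$, so
$\pi_h$ is a projection. Since $z$ is a chain map, \eqref{ibp} gives for
$u\in V^\ell$ and $\mu\in(V^{\ell+1}_h)'$
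\[
  \mu(D\pi_hu)=\sprod{u}{zD'\mu}=\sprod{u}{D^*z\mu}=\sprod{Du}{z\mu}=\mu(\pi_hDu).
\]
This is the commuting property.

The restriction of $\pi_hu$ to a cell $K$ is determined by the fields $z\mu$ with
$\mu\in\Sigma(e)$ and $e\subset K$. By Lemma~\ref{lem:inverses} they are supported
in $\Omega_K$, and they are computed from the stars of the faces of $K$ only. The
construction commutes with translations and with \eqref{dil}. To prove the
estimate we may therefore assume that $0\in K$ and $h_K=1$.

The shape constant bounds the number of cells in $\Omega_K$ and the ratios of
their diameters. It leaves finitely many possibilities for the abstract complex
of this patch, the order of its vertices, and the set of its simplices that lie
in $\partial\Omega$. Fix one of them. The vertex positions then range in a set
whose closure is compact and consists of placements with nondegenerate cells,
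possibly not embedded. On this closure the spaces $L(f)$ and $T^\EE(f)$,
$f\subset K$, have constant dimensions and vary continuously, and so do the maps
$\tau_f$ and $b_f$, with integrals taken cell by cell. The maps $\tau_f$ and
$\tau^0$ remain chain maps by continuity. The rest of the proof of
Lemma~\ref{lem:star} uses only \eqref{bf} and Lemma~\ref{lem:cohom} for the
abstract pairs $(\omega_f,\emptyset)$ and $(\omega_f,\omega_f\cap Y_f)$, so it holds
on the whole closure. Thus $Z(f)$ is exact with constant dimensions, $D^*$ has
constant rank on it, and $g_f$ is continuous. The sums in \eqref{lift} have a
bounded number of terms, so the piecewise polynomial fields $z\mu$ depend
continuously on the placement as well. The norm of $u\mapsto(\pi_hu)|_K$ is
therefore bounded on this compact set, which proves \eqref{pi}.
\end{proof}

\section{Hodge Laplace problems and the obstruction}
\label{sec:analysis}

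\subsection{Source and eigenvalue problems}

For a pure complex the spaces $W^\ell$ are the natural setting of the Hodge
Laplacian $DD^*+D^*D$. We check that the theory of \cite{AFW} applies to it.

\begin{theorem}\label{th:HL}
Consider a pure $\CC$-elliptic complex, and the spaces of
Theorem~\ref{th:main}(i) on a shape-regular family of meshes. The domain complex
has closed ranges and the compactness property, and the inclusion
$V_h\subset V$ is a quasi-isomorphism. For integers $0\le s\le p-w^\ell+1$,
\begin{equation}\label{approx}
  \norm{u-\pi^\ell_hu}_{L^2(K)}\le Ch_K^s\,|u|_{H^s(\Omega_K)} .
\end{equation}
Consequently the mixed Galerkin method for the Hodge Laplace source problem is
uniformly stable and convergent at every level, and the discrete eigenvalues and
eigenspaces converge without spurious modes as the mesh size tends to zero.
\end{theorem}

\begin{proof}
By \cite[Th.~1.1]{CM}, for every real $t$ the de Rham complex of the spaces
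$H^{t-k}(\Omega;\Lambda^k)$ has cohomology of dimension
$b_k=\dim H^k(\Omega;\RR)$. We apply Lemma~\ref{lem:red} to the scale
$X_w=H^{w^\ell-w}(\Omega)$. With $\gamma=w^\ell-w^{\ell-1}\ge1$, it shows that
$DH^\gamma$ has codimension at most $\sum_jb_{\ell-j}\dim\KK^j$ in the kernel of
$D^\ell$ in $W^\ell$ (for $\ell=0$, read $DH^\gamma=\{0\}$). On the other hand
$H^\ell(V_h)$ injects into $H^\ell(V)$ because of $\pi_h$, and it has exactly this
dimension by \eqref{cohom}. Hence the injection is bijective, and
$DV^{\ell-1}=DH^\gamma$.

This range is closed, being the range of a bounded operator with finite
codimension in a Hilbert space. By the open mapping theorem its elements have
potentials bounded in $H^\gamma$. The minimal potential is an orthogonal
projection of any other one, so by Rellich's theorem the minimal right inverse of
$D$ is compact. So is its adjoint. Since the cohomology is finite dimensional,
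the Hodge decomposition gives the compactness property.

The projection $\pi^\ell_h$ reproduces polynomials of degree $p-w^\ell$, so
\eqref{approx} follows from \eqref{pi} and the Bramble--Hilbert lemma. In
particular $\pi_hu\to u$ in $W^\ell$, and also in the graph norm for $u\in V^\ell$,
since $D\pi_hu=\pi_hDu$. We thus have approximating subcomplexes with uniformly
$W$-bounded cochain projections, in a closed complex with the compactness
property. These are the hypotheses under which the remaining assertions are
proved in \cite[Secs.~3.4--3.6]{AFW}.
\end{proof}

\begin{remark}
The formal adjoint of a $\CC$-elliptic complex is $\CC$-elliptic, with weights
$m-w^\ell_i$. Its domain complex is the Hilbert adjoint of the original complex
with homogeneous boundary conditions. Applying Theorem~\ref{th:HL} to it
therefore covers the Hodge Laplacian with these boundary conditions.
\end{remark}

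\subsection{Complexes that are not elliptic over $\CC$}
\label{sec:nogo}

\begin{proof}[Proof of Theorem~\ref{th:main}(ii)]
By Lemma~\ref{lem:alg}, some $\KK^\ell$ is infinite dimensional. Choose
$q>p+\max_iw^\ell_i$ with $\KK^\ell_q\ne0$. By \eqref{Kdual} there are a cycle
$\zeta\in F_\ell$ of degree $q$, and a polynomial field $u$ of weight $q$, such
that $D^\ell u=0$ and $\zeta u=1$. The operator $\Theta$ of Lemma~\ref{lem:alg}
annihilates the class of $\zeta$, that is, $\Theta\zeta=\eta D^\ell$ for some
$\eta\in F_{\ell+1}$.

Let $v$ be piecewise polynomial of degree at most $p$, with $D^\ell v=0$ in
$\Omega$. Then the distribution $\zeta v$ satisfies $\Theta(\zeta v)=0$, and it is
smooth because $\Theta$ is elliptic. It vanishes inside every cell, since the
entries of $\zeta$ are homogeneous of order greater than $p$. Hence $\zeta v=0$.
For a fixed $\varphi\in C^\infty_c(\Omega)$ of integral one we obtain
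\[
  1=\sprod{\zeta(u-v)}{\varphi}\le\norm{u-v}_{L^2}\norm{\zeta^*\varphi}_{L^2},
\]
which is the desired bound.
\end{proof}

\section{Applications}
\label{sec:appl}

\subsection{BGG complexes}

The constant-coefficient BGG complexes of \cite{AH,CapHu} are graded, and their
Sobolev cohomology on a ball is shown there to be finite dimensional. Averaged
Taylor polynomials of degree $p-w$ commute with differentiation. For every $p$
they retract the Sobolev complex onto $\cP[\EE]$. Thus $\KK$ is finite
dimensional, and these complexes are $\CC$-elliptic by Lemma~\ref{lem:alg}.

\begin{corollary}
In every dimension, each of these BGG complexes has conforming simplicial finite
elements of every sufficiently large degree, with local commuting projections
satisfying \eqref{pi}.
\end{corollary}

For instance, the Hessian complex has weights $0,2,3,\dots,n+1$, and the
elasticity (Calabi) complex has weights $0,1,3,4,\dots,n+1$. For both one can
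take $m=n+1$. For the conformal deformation complex, with $n\ge3$, one can take
$m=n+2$. All three are pure, so Theorem~\ref{th:HL} applies to them. This
includes the four-dimensional elasticity complex, whose second operator is the
linearized Riemann tensor. The degree required by \eqref{r} is large: for
elasticity in three dimensions it is $p\ge25$.

\subsection{Operators of constant complex rank}

The theorem also applies to a single operator for which no complex is given in
advance. See \cite{GS} for the class considered here and its annihilators.

\begin{corollary}
Let $\mathcal{A}$ be a homogeneous operator with constant coefficients whose
symbol has constant rank on $\CC^n\setminus\{0\}$. On every mesh there are finite
element spaces $U_h$ and $U'_h$ of arbitrarily high order, with
$\mathcal{A}U_h\subset U'_h$, and local projections $\pi_h$, $\pi_h'$ onto them,
with $\mathcal{A}\pi_h=\pi'_h\mathcal{A}$ on the domain of $\mathcal{A}$. Their
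$L^2$ norms depend on the mesh only through its shape constant.
\end{corollary}

\begin{proof}
By Hilbert's syzygy theorem, the matrix $\mathcal{A}$ is the first map of a finite
graded free resolution of its cokernel, and the same holds for its transpose.
Transposing the second resolution and joining it to the first along
$\mathcal{A}$ gives a finite graded complex. We shift its weights to make them
nonnegative. At any complex $\xi\ne0$ the rank is locally constant, so both
cokernels are free after localization and both resolutions split. The symbol
sequence is then exact at $\xi$, and Theorem~\ref{th:main}(i) applies. The source
and the target of $\mathcal{A}$ each have a single weight, so the two relevant
estimates in \eqref{pi} are $L^2$ bounds.
\end{proof}

\subsection{Complexes without finite elements}

The Dolbeault complex is elliptic, and its polynomial cohomology contains all
holomorphic polynomials. It falls under Theorem~\ref{th:main}(ii), and so does the
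planar conformal Killing operator, which is the Cauchy--Riemann operator. The
obstruction may also occur beyond the first level. The self-duality complex
\[
  0\to\Lambda^0\xrightarrow{\ d\ }\Lambda^1\xrightarrow{\ d^+\ }\Lambda^2_+\to0
  \qquad\text{on }\RR^4
\]
is elliptic and has $\KK^0=\RR$. For $\xi=dx_1+i\,dx_2$, however, the form
$\xi\wedge(dx_3-i\,dx_4)$ is nonzero and anti-self-dual, so the symbol sequence is
not exact at $\Lambda^1$. Although this complex is a quotient of the de Rham
complex, it has no convergent finite element subcomplexes of bounded degree with
bounded commuting projections.

\section{Conclusion}

We have shown that, among graded elliptic complexes with constant coefficients,
ellipticity over $\CC$ is necessary and sufficient for the existence of conforming
finite elements of bounded degree with convergent commuting projections. When it
holds, the elements exist on all simplicial meshes in every dimension, the
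projections are local, and in the pure case the Hodge Laplace source and
eigenvalue problems are correctly approximated.

The projections have, as in broken FEEC, a factorization into a local projection
and a conforming one, carried out on the stars of the mesh. Their construction
involves only finite dimensional problems, and it applies to any elements that
satisfy Assumption~\ref{as:fe}. We have not tried to minimize the smoothness or
the degree in \eqref{r}, and our constants depend on the degree. Finding
economical elements for a given complex remains a separate problem.

\end{document}
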